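\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{indentfirst}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{pro}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\na}{\nabla}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ol}{\overline}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

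\title{Resolution into Lane--Emden Stars for Lions--Feireisl's Weak Solutions
to the Barotropic Compressible Navier--Stokes Equations with Self-Gravitation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the large time behavior of finite energy weak solutions to the
barotropic compressible Navier--Stokes equations in $\R^3$ when the potential
force is the gravitational field of the gas itself. Let $\ga>3/2$, and let the
data have finite mass and finite energy, with no symmetry, smallness or moment
condition. Then the kinetic energy tends to zero, and the density resolves in
$L^\ga$ into a finite or countable sum of Lane--Emden stars with fixed masses,
whose mutual distances tend to infinity. The convergence holds as
$t\to\infty$, not merely along sequences of times. Moreover, at least one star
is always formed, however large the initial energy is. The main new tools are a
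bound for the mass flux through a nearly empty region by the dissipated energy,
and a virial inequality localized by a ball construction.
\end{abstract}

\section{Introduction and main results}

A viscous barotropic gas driven by a potential force obeys the system
\begin{equation}\label{ns}
\begin{cases}
\rho_t+\div(\rho u)=0,\\
(\rho u)_t+\div(\rho u\otimes u)-\mu\Delta u-(\mu+\lambda)\na\div u+\na P=\rho\na F,
\end{cases}
\end{equation}
for the density $\rho(t,x)\ge0$ and the velocity $u(t,x)\in\R^3$. We assume
throughout that the viscosity coefficients are constant and that
\begin{equation}\label{par}
P=\rho^\ga,\qquad \ga>\tfrac32,\qquad \mu>0,\qquad 2\mu+3\lambda\ge0 .
\end{equation}
In this paper $x\in\R^3$, and $F$ is the Newtonian potential of the gas:
\begin{equation}\label{pot}
F=\N\rho,\qquad \N f:=|x|^{-1}*f .
\end{equation}
The density and the velocity vanish at infinity, and
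\begin{equation}\label{ini}
\rho(0,\cdot)=\rho_0,\qquad (\rho u)(0,\cdot)=\mathbf m_0,\qquad
M:=\int\rho_0\,dx\in(0,\infty).
\end{equation}
This is the Cauchy problem for the Navier--Stokes--Poisson equations of gaseous
stars.

We first recall what is known when $F$ is prescribed and the gas fills a bounded
domain. Weak solutions with large data were constructed by Lions \cite{L2} for
$\ga\ge9/5$ and by Feireisl--Novotn\'y--Petzeltov\'a \cite{FNP} for $\ga>3/2$.
Feireisl--Petzeltov\'a \cite{FP} and Novotn\'y--Stra\v skraba \cite{NS} proved
that they converge to the static state if that state is unique. Exponential
convergence was obtained by Peng--Shi--Wu \cite{PSW} for $F=0$, and by
Kang--Peng--Xiong \cite{KPX} for large $F$ when the static density has a positive
lower bound. Song--Xiong \cite{SX} made the latter estimate uniform with respect
to the solution. These decay results use that the domain is bounded, that the
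static state is unique, and that it has no vacuum (see \cite[Remark 1.2]{KPX}).
All three properties fail for the potential \eqref{pot}.

For self-gravitating gases, finite energy weak solutions were constructed by
Ducomet--Feireisl--Petzeltov\'a--Stra\v skraba \cite{DFPS}. The static states are
the Lane--Emden stars. Rein \cite{R} proved their conditional orbital stability
for $\ga>4/3$ by a variational argument. The results on convergence to a star
that we know of assume spherical symmetry. Ducomet--Zlotnik \cite{DZ} studied
flows around a hard core. For the free boundary problem, Luo--Xin--Zeng
\cite{LXZ} proved asymptotic stability under small radial perturbations when
$4/3<\ga<2$, Jang--Tice \cite{JT} proved instability when $6/5<\ga<4/3$, and
Cheng--Lin--Wang \cite{CLW} treated general pressure laws. Global radial classical
solutions with large data and degenerate viscosities were recently obtained by
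Wang--Zhang--Zhu \cite{WZZ}. These works leave open the basic question about a
general cloud of gas: does it condense into stars? We prove that every finite
energy weak solution of \eqref{ns}--\eqref{ini} does.

We need some notation for the static states. For $f\ge0$, the internal and the
gravitational energy are
\[
U(f):=\frac1{\ga-1}\int f^\ga dx,\qquad
W(f):=\frac12\iint\frac{f(x)f(y)}{|x-y|}\,dxdy .
\]
The static problem is
\begin{equation}\label{stat}
\na\si^\ga=\si\na\N\si\quad\text{in }\mathcal D'(\R^3),\qquad 0\le\si\in L^1\cap L^\ga .
\end{equation}
For each $m>0$ it has exactly one radial solution $\si_m$ of mass $m$, the
\emph{Lane--Emden star}. Every nonzero solution is a translate of some $\si_m$
(Lemma \ref{l:stat}). The support of $\si_m$ is a ball of radius
$R(m)=R(1)m^{(\ga-2)/(3\ga-4)}$, and
\begin{equation}\label{star}
W(\si_m)=3(\ga-1)U(\si_m),\qquad U(\si_m)-W(\si_m)=-c_\ga m^\beta,\qquad
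\beta:=\frac{5\ga-6}{3\ga-4}>1,
\end{equation}
with $c_\ga>0$. We put $\si_0:=0$ and $D^1:=\{v\in L^6(\R^3):\na v\in L^2(\R^3)\}$.

\begin{definition}[\cite{DFPS,FNP,L2}]\label{def}
A pair $(\rho,u)$ is a finite energy weak solution of \eqref{ns}--\eqref{ini} if
it has the following properties.

$\bullet$ $0\le\rho\in C([0,\infty);L^1)$, and for every $T>0$ one has
$\rho\in L^\infty(0,T;L^\ga)$, $u\in L^2(0,T;D^1)$ and
$\rho|u|^2\in L^\infty(0,T;L^1)$.

$\bullet$ The system \eqref{ns} holds in $\mathcal D'((0,\infty)\times\R^3)$, and
the data \eqref{ini} are attained weakly.

$\bullet$ For every $b\in C^1[0,\infty)$ which is constant near infinity,
\begin{equation}\label{ren}
b(\rho)_t+\div(b(\rho)u)=(b(\rho)-\rho b'(\rho))\div u
\quad\text{in }\mathcal D'((0,\infty)\times\R^3).
\end{equation}

$\bullet$ The energy $E(t):=\frac12\int\rho|u|^2dx+U(\rho(t))-W(\rho(t))$ satisfies
\begin{equation}\label{en}
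\frac{dE}{dt}+\int\big(\mu|\na u|^2+(\mu+\lambda)(\div u)^2\big)dx\le0
\quad\text{in }\mathcal D'(0,\infty),
\end{equation}
and $E(t)\le E_0:=\int\frac{|\mathbf m_0|^2}{2\rho_0}dx+U(\rho_0)-W(\rho_0)<\infty$ for
almost every $t$.
\end{definition}

Such solutions exist whenever $0\le\rho_0\in L^1\cap L^\ga$, $\mathbf m_0=0$ on
$\{\rho_0=0\}$ and $|\mathbf m_0|^2/\rho_0\in L^1$. We refer to \cite{DFPS}, to
\cite{Mu} for the differential form \eqref{en} of the energy inequality, and to
\cite[Chapter 4]{F} for the continuity of renormalized solutions in $L^1$. We use
only Definition \ref{def}, and no particular construction. Our main result is the
following.

\begin{theorem}\label{t1}
Let $(\rho,u)$ be any finite energy weak solution of \eqref{ns}--\eqref{ini}. Then
there is a nonempty, finite or countable, family of masses
$M_1\ge M_2\ge\dots>0$ with $\sum_jM_j\le M$, and there are curves
$x_j\in C^1([0,\infty);\R^3)$ with $x_j'\in L^2(0,\infty)$, such that the following
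statements hold as $t\to\infty$.

{\rm(i)} $x_j'(t)\to0$, and $|x_i(t)-x_j(t)|\to\infty$ for $i\ne j$.

{\rm(ii)} $\rho(t,x_j(t)+\cdot)\to\si_{M_j}$ in $L^\ga_\loc(\R^3)$. Moreover, for every
finite $J$ not exceeding the number of stars,
\begin{equation}\label{res}
\int\Big|\rho(t,x)-\sum_{j\le J}\si_{M_j}(x-x_j(t))\Big|^\ga dx
\longrightarrow\sum_{j>J}\int\si_{M_j}^\ga\,dx .
\end{equation}
The right side is zero if $J$ is the number of stars, and it tends to zero as
$J\to\infty$ if there are infinitely many.

{\rm(iii)} Outside a null set of times,
\begin{equation}\label{enlim}
\int\rho|u|^2dx\longrightarrow0,\qquad E(t)\longrightarrow-c_\ga\sum_jM_j^\beta<0 .
\end{equation}
\end{theorem}

\begin{remark}
The data may be large, may contain vacuum, and need have no symmetry and no finite
moment. The range $\ga>3/2$ is that of the Lions--Feireisl theory and contains
$\ga=5/3$. In the language of dispersive equations, Theorem \ref{t1} is a soliton
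resolution in continuous time. It also says that complete dispersal never
occurs: the energy of every solution eventually becomes negative.
\end{remark}

\begin{remark}
We do not prove that there is only one star, or that $\sum_jM_j=M$, and we give no
rate. Section \ref{s:disc} contains a lower bound for $M_1$ and a criterion for
$M_1=M$. As usual for the Cauchy problem, the viscous operator acts also in the
vacuum region, so our results do not concern the free boundary problem.
\end{remark}

Let us explain the proof. Along a sequence of times, a decomposition into stars
follows from known tools. These are the compactness argument for time translates
of \cite{FP,NS} (we use Young measures, as in \cite{SX}), the
concentration-compactness method \cite{L1}, and the symmetry theorem of
Carrillo--Hittmeir--Volzone--Yao \cite{CHVY}. Two difficulties remain.

The first is that the masses might depend on the sequence, since the energy fixes
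only $\sum_jM_j^\beta$. The mass flux out of a star is at most $C\|\na u\|_{L^2}$,
which is only square integrable in time. We show that in a nearly empty region
where the field does not vanish, the flux is \emph{quadratic} in $\na u$ (Lemma
\ref{l:flux}). To this end we replace the Bogovskii test function of
\cite{PSW,KPX} by the convolution of the truncated density with a Stokeslet
pointing along the field. This test function is divergence free, so the pressure
drops out. The Stokeslet is positive in the direction of the field, so the force
term controls the $H^{-1}$ norm of the truncated density. It follows that a star
present at a late time persists forever, and that its mass converges.

The second difficulty is to exclude complete dispersal. The virial identity is not
available, because the field $x$ is not admissible in the viscous term. If one cuts
$x$ off at the natural length $t^{1/4}$, the error has exactly the size of the main
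terms. We show instead that most of the pressure sits on small balls, whose radius
is comparable to the Jeans length. The ball construction of Jerrard \cite{J} and
Sandier \cite{S}, which comes from Ginzburg--Landau theory, then yields a
$1$-Lipschitz field that dilates most of these balls and has much smaller support.
This gives a virial inequality with negligible viscous error (Lemma \ref{l:vir}).

Section \ref{s:pre} collects the tools. Theorem \ref{t1} is proved in Section
\ref{s:proof}, and Section \ref{s:disc} discusses the number of stars. We write
$\|\cdot\|_p$ for the norm of $L^p(\R^3)$, and $U(t)$, $W(t)$ for $U(\rho(t))$,
$W(\rho(t))$. Constants $C$ depend only on $\ga,\mu,\lambda,M,E_0$, except where
further dependence is indicated.

\section{Preliminaries}\label{s:pre}

Let $0\le f\in L^1\cap L^{3/2}$. The Hardy--Littlewood--Sobolev inequality and
interpolation give
\begin{equation}\label{hls}
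\begin{gathered}
8\pi W(f)=\|\na\N f\|_2^2\le C\|f\|_{6/5}^2\le C\|f\|_1\|f\|_{3/2},\\
\|\na\N f\|_3\le C\|f\|_{3/2},\qquad
\big\||x|^{-2}*f\big\|_\infty\le C\|f\|_1^{1/3}\|f\|_\infty^{2/3}.
\end{gathered}
\end{equation}
Since $W(f)^{1/2}$ is a multiple of the $\dot H^{-1}$ norm of $f$,
\begin{equation}\label{dual}
\big\||x|^{-2}*f\big\|_2\le CW(f)^{1/2},\qquad
\int f|v|\,dx\le CW(f)^{1/2}\|\na v\|_2\quad(v\in D^1).
\end{equation}
For a bounded vector field $w$ with $\na w\in L^\infty$, respectively $\na w\in L^3$,
\begin{equation}\label{self}
\Big|\int f\na\N f\cdot w\,dx\Big|\le\operatorname{Lip}(w)\,W(f),\qquad
\Big|\int f\na\N f\cdot w\,dx\Big|\le C\int|\na\N f|^2|\na w|\,dx .
\end{equation}
The first bound follows by symmetrizing the double integral. The second follows from
$4\pi f\na\N f=\div(\frac12|\na\N f|^2\mathbb I-\na\N f\otimes\na\N f)$.

Fix $0\le\vp_0\in C_c^\infty(-1,1)$ with integral one. For $\tau\ge1$ set
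\[
d(\tau):=\Big(\int_{\tau-1}^{\tau+1}\|\na u\|_2^2\,dt\Big)^{1/2},\qquad
\av{f}_\tau:=\int\vp_0(t-\tau)f(t)\,dt .
\]

\begin{lemma}\label{l:basic}
We have $\int\rho(t)dx=M$ and $\|\rho(t)\|_\ga\le C$ for all $t$, and
$\int_0^\infty\|\na u\|_2^2dt\le C$. In particular $d(\tau)\to0$ as $\tau\to\infty$.
Outside a null set, $E$ is nonincreasing and has a finite limit $E_\infty$, and
\begin{equation}\label{kin}
\int\rho|u|^2dx+\|\rho u\|_1^2+\|\rho u\|_{6/5}^2\le C\|\na u\|_2^2 .
\end{equation}
If $s,t\in[\tau-1,\tau+1]$ and $\psi$ is bounded and Lipschitz, then
\begin{equation}\label{slow}
\Big|\int(\rho(t)-\rho(s))\psi\,dx\Big|\le C\|\na\psi\|_\infty d(\tau),\qquad
|W(t)^{1/2}-W(s)^{1/2}|\le Cd(\tau)^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
Mass is conserved because $\rho u\in L^\infty(0,T;L^1)$. By \eqref{hls} and
interpolation, $W\le CU^{1/(3\ga-3)}$, and the exponent is less than one. So
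$E\le E_0$ bounds $U(t)$ for almost every $t$, and then for all $t$ by Fatou's lemma.
Hence $E$ is bounded below, and \eqref{en} gives the claims on $E$ and $\na u$.
The inequalities of H\"older and Sobolev give \eqref{kin}. The identity
$\rho(t)-\rho(s)=-\div\int_s^t\rho u$ gives the first part of \eqref{slow}, and also
$\|\na F(t)-\na F(s)\|_{6/5}\le Cd(\tau)$. Interpolation with $\|\na F\|_3\le C$ gives
the second part.
\end{proof}

The classification of static states rests on the following case of
\cite[Theorem 2.2]{CHVY}: \emph{if $0\le\si\in L^1\cap L^\infty(\R^3)$,
$\si^\ga\in H^1_\loc$ and $\na\si^\ga=\si\na\N\si$, then a translate of $\si$ is radial
and nonincreasing.}

\begin{lemma}\label{l:stat}
Every solution of \eqref{stat} has the form $\si_m(\cdot-y)$ with $m\ge0$, $y\in\R^3$.
\end{lemma}

\begin{proof}
Since $\ga>3/2$, we have $\na\N\si\in L^s$ for some $s>3$, and $\si^\ga\in W^{1,1}$. The
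chain rule for $(\si^\ga+\ep)^{1-1/\ga}$ gives $|\na\si^{\ga-1}|\le|\na\N\si|$ as
$\ep\to0$. By Morrey's inequality $\si$ is bounded, so $\si^\ga$ is Lipschitz and the
quoted theorem applies. Where it is positive, $\xi=\si^{\ga-1}$ is then a radial
solution of $\frac{\ga}{\ga-1}\Delta\xi=-4\pi\xi^{1/(\ga-1)}$. This is the Lane--Emden
equation with index less than $5$. Its solution is determined by its central
value and has a first zero \cite[Chapter IV]{Ch}. By scaling,
$\si_m(x)=m^{2/(3\ga-4)}\si_1(m^{(2-\ga)/(3\ga-4)}x)$. Testing \eqref{stat} with $x$
now gives \eqref{star}.
\end{proof}

Next we measure how far the solution is from being static. Let
$q:=\max\{6,\frac{3\ga}{2\ga-3}\}$.

\begin{lemma}\label{l:test}
Let $I\subset(0,\infty)$ be a bounded open interval and $\vp\in C_c^\infty(I)$. Suppose
that $w$ and $\div w$ are bounded on $I\times\R^3$, and that $w\in L^\infty(I;D^1)$,
$\na w\in L^\infty(I;L^q)$, $w_t\in L^2(I;L^6)$. Then
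\begin{equation}\label{test}
\begin{aligned}
&\Big|\iint\vp\,(P\div w+\rho\na F\cdot w)\,dxdt\Big|\\
&\quad\le C\int\Big((|\vp|+|\vp'|)\|\na w\|_2+|\vp|\,\|w_t\|_6
+|\vp|\,\|\na w\|_q\|\na u\|_2\Big)\|\na u\|_2\,dt .
\end{aligned}
\end{equation}
The same holds with $q$ replaced by $\infty$.
\end{lemma}

\begin{proof}
By the momentum equation, the integral on the left equals
\[
\iint\Big(\vp\big(\mu\na u:\na w+(\mu+\lambda)\div u\,\div w-\rho u\otimes u:\na w
-\rho u\cdot w_t\big)-\vp'\rho u\cdot w\Big)dxdt .
\]
To justify this, mollify $w$ and cut it off at infinity. The terms containing $P$ and
$\rho\na F$ converge by dominated convergence, since these functions belong to
$L^\infty(I;L^1)$. For the other terms use \eqref{kin} and
$\int\rho|u|^2|\na w|dx\le\|\rho\|_s\|u\|_6^2\|\na w\|_q$, where
$\frac1s=\frac23-\frac1q$ and thus $\frac32\le s\le\ga$. The same bounds give \eqref{test}.
\end{proof}

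We shall use a localized form of the test function $\na\Delta^{-1}b(\rho)$ of Lions
\cite{L2}. Fix a smooth $h$ with $h=0$ on $[0,\frac12]$, $h=1$ on $[1,\infty)$ and
$0\le h'\le4$. For $\ell>0$ let
\[
\Gamma_\ell(x):=\big(1-h(|x|/\ell)\big)\frac{x}{4\pi|x|^3},\qquad\text{so that}\quad
\div\Gamma_\ell=\de_0-k_\ell,\quad 0\le k_\ell\le C\ell^{-3}\mathbf 1_{B(0,\ell)} .
\]
Since $\Gamma_\ell=\na\Delta^{-1}(\de_0-k_\ell)$, we have, uniformly in $\ell$ and for
$1<p<\infty$,
\begin{equation}\label{cz}
\|\na(\Gamma_\ell*f)\|_p\le C_p\|f\|_p,\quad \|\Gamma_\ell*f\|_6\le C\|f\|_2,\quad
\|\Gamma_\ell*f\|_\infty\le C\|f\|_1^{1/3}\|f\|_\infty^{2/3}.
\end{equation}
Call $b\in C^1[0,\infty)$ \emph{admissible} if $b(0)=0$, $0\le b\le1$ and $|sb'(s)|\le4$.
Examples are $h(s/\ka)$ with $\ka>0$, the function $b_0(s):=s/(1+s)$, and $b_0^2$. By
approximation, \eqref{ren} holds for admissible $b$. Hence, if $\chi:\R^3\to[0,1]$ is
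Lipschitz, the function $g=\chi b(\rho)$ satisfies
\begin{equation}\label{geq}
g_t+\div(gu)=f,\qquad \|gu\|_6+\|f\|_2\le C\big(1+\|b(\rho)\na\chi\|_3\big)\|\na u\|_2,
\end{equation}
where $f=b(\rho)u\cdot\na\chi+\chi(b(\rho)-\rho b'(\rho))\div u$. Taking
$w=\Gamma_\ell*g$ in Lemma \ref{l:test}, we obtain
\begin{equation}\label{pid}
\begin{aligned}
&\Big|\iint\vp\,\big(Pg-P\,(k_\ell*g)+\rho\na F\cdot(\Gamma_\ell*g)\big)dxdt\Big|\\
&\quad\le C\int\Big((|\vp|+|\vp'|)\|g\|_2
+|\vp|\big(1+\|g\|_q+\|b(\rho)\na\chi\|_3\big)\|\na u\|_2\Big)\|\na u\|_2\,dt,
\end{aligned}
\end{equation}
with $C$ independent of $\ell,b,\chi,\vp$. A first consequence is that a dilute region
carries little pressure.

\begin{lemma}\label{l:dilute}
Let $\tau\ge1$, and let $\ell,m,\ka>0$ satisfy
$\vartheta:=\max\{(m/(\ka\ell^3))^{1/6},\,m^{2/3}\ka^{4/3-\ga}\}\le1$. Let
$0\le\chi\le1$ and $|\na\chi|\le1/\ell$. Suppose that $\int_{B(x,3\ell)}\rho(t)\le m$
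whenever $x\in\supp\chi$ and $|t-\tau|\le1$. Then, with $d=d(\tau)$,
\begin{equation}\label{dilute}
\av{\int\chi P\,dx}_\tau\le C\ka^{\ga-1}+C\vartheta\av{U+W}_\tau+C\ka^{-1/2}d
+C\big(1+\ka^{-1/q}+\ell^{-1}\ka^{-1/3}\big)d^2 .
\end{equation}
\end{lemma}

\begin{proof}
Use \eqref{pid} with $\vp=\vp_0(\cdot-\tau)$ and $g=\chi h(\rho/\ka)$. Since
$h(\rho/\ka)\le\min\{1,2\rho/\ka\}$, its right side is bounded by the last two terms of
\eqref{dilute}. Moreover $\chi P\le Pg+\ka^{\ga-1}\rho$ and
$k_\ell*g\le Cm/(\ka\ell^3)\le C\vartheta$. By \eqref{self} it remains to estimate
$\int|\na F|^2|\na w|$ for $w=\Gamma_\ell*g$.

Let $\{z_i\}$ be a maximal $\ell$-separated subset of $\supp\chi$. The balls
$B_i=B(z_i,2\ell)$ cover $\supp w$, and the balls $B_i'=B(z_i,3\ell)$ have bounded
overlap. On $B_i$ we have $w=\Gamma_\ell*(g\mathbf 1_{B_i'})$, so
$\|\na w\|_{L^6(B_i)}\le C(m/\ka)^{1/6}$. The interior estimate for $-\Delta F=4\pi\rho$
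and H\"older's inequality give
\[
\|\na F\|_{L^{12/5}(B_i)}^2\le C\|\rho\|_{L^{4/3}(B_i')}^2+C\ell^{-1/2}\|\na F\|_{L^2(B_i')}^2
\le C\int_{B_i'}\big(m^{1/2}\rho^{3/2}+\ell^{-1/2}|\na F|^2\big)dx .
\]
Sum over $i$ and use $\rho^{3/2}\le\ka^{3/2-\ga}(\ka^{\ga-1}\rho+P)$. This gives
\[
\int|\na F|^2|\na w|\,dx\le Cm^{2/3}\ka^{-1/6}\int\rho^{3/2}dx+C\vartheta W
\le C\vartheta(\ka^{\ga-1}+U+W).\qedhere
\]
\end{proof}

Our last tool is geometric. The growth process in its proof is due to Jerrard
\cite{J} and Sandier \cite{S}. For a finite family $\cF$ of closed balls, let $r(\cF)$
be the sum of the radii.

\begin{lemma}\label{l:balls}
To each finite family $\cF$ of closed balls one can associate a finite family $\cF^*$ of
closed balls and a $1$-Lipschitz field $w_\cF:\R^3\to\R^3$ such that:

{\rm(i)} $\cF^*$ covers $\cF$, each ball of $\cF^*$ contains a ball of $\cF$, and
$r(\cF^*)\le e\,r(\cF)$;

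{\rm(ii)} $w_\cF=0$ outside $\bigcup\cF^*$, and $\na w_\cF=\mathbb I$ almost everywhere in
$\bigcup\cF$.
\end{lemma}

\begin{proof}
Two closed balls that meet lie in a ball whose radius is the sum of their radii. By
finitely many such mergers, replace $\cF$ by a disjoint family $\cF(0)$. Let the radii
grow like $e^s$, with fixed centers, until two balls touch. Then merge until the family
is disjoint again, and continue. This defines $\cF(s)$ for $0\le s\le1$, and
$\cF^*:=\cF(1)$ satisfies (i). With $z_B$ the center of $B$, put
\[
w_\cF(x):=\int_0^1\sum_{B\in\cF(s)}(x-z_B)\mathbf 1_B(x)\,ds .
\]
Let $(s_1,s_2)$ be a maximal interval without mergers. A ball with center $z$ and
radius $r$ at time $s_1$ contributes $(x-z)\theta(x)$, where $\theta(x)$ is the measure
of $\{s\in(s_1,s_2):re^{s-s_1}\ge|x-z|\}$. This field is Lipschitz. Its gradient is
$\theta\mathbb I-n\otimes n$, with $n=(x-z)/|x-z|$, in the shell
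$r<|x-z|<re^{s_2-s_1}$, and it is $\theta\mathbb I$ elsewhere.

A point of this shell is covered for the first time during $(s_1,s_2)$, and by this
ball. So the shells are disjoint from each other and from $\bigcup\cF$. The sum of all
the functions $\theta$ lies in $[0,1]$ and equals $1$ on $\bigcup\cF$. Hence $\na w_\cF$ is
symmetric with eigenvalues in $[-1,1]$, and (ii) holds.
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s:proof}

Set $U_\infty:=-E_\infty/(3\ga-4)$. We deduce the theorem from three propositions,
which are proved afterwards. The first is the decomposition along sequences.

\begin{pro}\label{p1}
{\rm(i)} Let $t_n\to\infty$, $y_n\in\R^3$ and $\rho_n(t,x):=\rho(t_n+t,y_n+x)$. There are a
subsequence, $m\in[0,M]$ and $y\in\R^3$ such that $\rho_n(t)\to\si_m(\cdot-y)$ in
$L^1_\loc$, uniformly for $|t|\le1$, and $\rho_n\to\si_m(\cdot-y)$ in
$L^\ga_\loc((-1,1)\times\R^3)$.

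{\rm(ii)} Every sequence $t_n\to\infty$ has a subsequence with the following property.
There is an at most countable, possibly empty, family of masses $m_j>0$ and points
$y_j^n$ such that
\[
|y_i^n-y_j^n|\to\infty\ \ (i\ne j),\qquad \rho(t_n,y_j^n+\cdot)\to\si_{m_j}\ \text{in }L^1_\loc,
\qquad\sum_jU(\si_{m_j})=U_\infty .
\]

{\rm(iii)} $U(t)\to U_\infty$ as $t\to\infty$, and $\int\rho|u|^2dx\to0$ outside a null set
of times.
\end{pro}

The second says that stars persist. A \emph{track of mass $m>0$} is a $C^1$ curve $X$,
defined on a half-line $[T,\infty)$, such that $X'\in L^2$ and, as $t\to\infty$,
$X'(t)\to0$ and $\rho(t,X(t)+\cdot)\to\si_m$ in $L^1_\loc$.

\begin{pro}\label{p2}
Let $t_n\to\infty$ and $\rho(t_n,y_n+\cdot)\to\si_m$ in $L^1_\loc$, with $m>0$. For large
$n$ there is a track $X_n$ on $[t_n,\infty)$ with $X_n(t_n)=y_n$, whose mass tends to $m$
as $n\to\infty$. Moreover, for every choice of $s_n\ge t_n$,
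\begin{equation}\label{unif}
\rho(s_n,X_n(s_n)+\cdot)\to\si_m\quad\text{in }L^1_\loc .
\end{equation}
\end{pro}

The third excludes complete dispersal.

\begin{pro}\label{p3}
$U_\infty>0$.
\end{pro}

\begin{proof}[\bf Proof of Theorem \ref{t1}]
Let $X,\tilde X$ be tracks of masses $m,\tilde m$. If $X-\tilde X\to z$ along a sequence
of times tending to infinity, then $\si_m=\si_{\tilde m}(\cdot+z)$, so $z=0$ and
$m=\tilde m$. By continuity, $|X-\tilde X|$ therefore tends either to $0$ or to $\infty$.
In the first case we call the tracks equivalent.

By Fatou's lemma, the masses of pairwise inequivalent tracks add up to at most $M$.
Hence there are at most countably many classes, and their masses can be listed as
$M_1\ge M_2\ge\cdots$. Choose representatives $x_j$ and extend them to $[0,\infty)$. Then
(i) holds. Fatou's lemma and Proposition \ref{p1}(iii) give
$\sum_jU(\si_{M_j})\le U_\infty$.

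For the converse inequality, take $t_n,m_j,y_j^n$ from Proposition \ref{p1}(ii), and keep
finitely many indices $j\le J$. Let $X_j^n$ be the tracks given by Proposition \ref{p2}.
Suppose that $X_i^n$ and $X_j^n$, $i\ne j$, were equivalent for infinitely many $n$. As
$|y_i^n-y_j^n|\to\infty$, there would be $s_n\ge t_n$ with $|X_i^n(s_n)-X_j^n(s_n)|=1$. By
\eqref{unif}, $\si_{m_i}=\si_{m_j}(\cdot+z)$ with $|z|=1$, which is impossible. So these
$J$ tracks are inequivalent for large $n$. Letting $n\to\infty$ we get
$\sum_jU(\si_{M_j})\ge\sum_{j\le J}U(\si_{m_j})$. Consequently
\begin{equation}\label{ident}
\sum_jU(\si_{M_j})=U_\infty=\lim_{t\to\infty}U(t).
\end{equation}
By Proposition \ref{p3} the family is not empty. Now \eqref{star} and Proposition
\ref{p1}(iii) give \eqref{enlim}.

Finally fix $J$ and $R>\max_{j\le J}R(M_j)$. Let $O(t)$ be the complement of the balls
$B(x_j(t),R)$, $j\le J$. By Fatou's lemma,
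\[
\liminf_{t\to\infty}\int_{B(x_j(t),R)}\rho^\ga dx\ge\int\si_{M_j}^\ga dx\quad(j\le J),\qquad
\liminf_{t\to\infty}\int_{O(t)}\rho^\ga dx\ge\sum_{j>J}\int\si_{M_j}^\ga dx .
\]
By \eqref{ident}, all these lower limits are limits and equality holds. On each ball,
convergence in $L^1$ together with convergence of the $L^\ga$ norm implies convergence in
$L^\ga$. This proves (ii).
\end{proof}

\subsection{Proof of Proposition \ref{p1}}

(i) We have $d(t_n)\to0$. By \eqref{slow} and \eqref{geq}, along a subsequence,
\[
\rho_n(t)\rightharpoonup\si\ \text{ in }L^\ga,\qquad
b_0(\rho_n(t))\overset{*}{\rightharpoonup}\ol b,\quad
b_0^2(\rho_n(t))\overset{*}{\rightharpoonup}\ol{b^2}\ \text{ in }L^\infty,
\]
uniformly for $|t|\le1$. The limits do not depend on $t$, and $\int\si\,dx\le M$. Since
$\ga>3/2$, the operator $\na\N$ is compact from $L^\ga(B(0,R))$ to $L^3_\loc$. The mass
outside $B(0,R)$ creates a field of size $O(R^{-2})$ on a fixed compact set. Hence
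$\na\N\rho_n(t)\to\na\N\si$ in $L^3_\loc$, uniformly in $t$.

Let $0\le\vp\in C_c^\infty(-1,1)$. Apply \eqref{pid} to the translated solution, with
$\ell=1$, $\chi=1$ and $g=h(\rho_n/\ka)$, $\ka\ge1$. Since $\|g\|_1\le2M/\ka$, we get from
\eqref{cz}
\[
\limsup_{n\to\infty}\iint_{\{\rho_n\ge\ka\}}\vp\,\rho_n^\ga\,dxdt\le C(\vp)\ka^{-1/3}.
\]
Thus $\rho_n^\ga$ is locally equi-integrable. We may assume that
$\rho_n^\ga\rightharpoonup\ol P$ and $\rho_n^\ga b_0(\rho_n)\rightharpoonup\ol{Pb}$ in
$L^1_\loc((-1,1)\times\R^3)$, and that $\rho_n$ generates a Young measure $\nu_{t,x}$. By
\eqref{test},
\begin{equation}\label{limeq}
\na\ol P=\si\na\N\si .
\end{equation}

Now let $\chi\in C_c^\infty(\R^3;[0,1])$, $g_n=\chi b_0(\rho_n)$ and $g=\chi\ol b$. The
functions $\Gamma_1*g_n$ and $k_1*g_n$ have a common compact support in $x$ and converge
uniformly. So \eqref{pid} gives
\[
\iint\vp\,\big(\chi\ol{Pb}-\ol P\,(k_1*g)+\si\na\N\si\cdot(\Gamma_1*g)\big)dxdt=0 .
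\]
Testing \eqref{limeq} with $\vp\,\Gamma_1*g$ gives the same identity with $\ol P\,\ol b$ in
place of $\ol{Pb}$. Therefore
\[
\iint(r^\ga-s^\ga)(b_0(r)-b_0(s))\,d\nu_{t,x}(r)d\nu_{t,x}(s)=2(\ol{Pb}-\ol P\,\ol b)=0,
\]
and $\nu_{t,x}$ is a Dirac mass almost everywhere. With the equi-integrability, this gives
$\rho_n\to\si$ in $L^\ga_\loc((-1,1)\times\R^3)$. In particular $\ol P=\si^\ga$, and Lemma
\ref{l:stat} applies to $\si$. Also $\ol b=b_0(\si)$ and $\ol{b^2}=b_0^2(\si)$. Hence
$b_0(\rho_n(t))\to b_0(\si)$ in $L^2_\loc$, uniformly in $t$. As $\rho_n(t)$ is bounded in
$L^\ga$, the uniform convergence in $L^1_\loc$ follows.

\medskip
(ii) Suppose that $m_i,y_i^n$ have been chosen for $i<j$. Let $s_j$ be the supremum of
all $m\ge0$ such that, along some subsequence, $\rho(t_n,y^n+\cdot)\to\si_m$ in $L^1_\loc$
for some $y^n$ with $|y^n-y_i^n|\to\infty$ for all $i<j$. If $s_j=0$, stop. Otherwise
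choose such $m_j\ge s_j/2$ and $y_j^n$, and pass to the subsequence. We have
$\sum m_j\le M$. If the process does not stop, then $s_j\to0$, and we take the diagonal
subsequence.

Let $\eta>0$. In Lemma \ref{l:dilute} take $\ell=1$ and $\ka=m^{1/(2\ga)}$, with $m>0$ so
small that $\vartheta\le1$ and the first two terms on the right of \eqref{dilute} add up
to at most $\eta$. Let $J$ be any index with $s_{J+1}<m$. Let $R>R(m_j)$ for $j\le J$, and
put
\[
\chi_n(x):=\min\Big\{1,\big(\dist(x,\{y_j^n\}_{j\le J})-R-3\big)_+\Big\},
\]
with $\chi_n=1$ if $J=0$. For large $n$, the hypothesis of Lemma \ref{l:dilute} holds with
$\tau=t_n$. Indeed, let $x^n\in\supp\chi_n$, and apply (i) along a subsequence. If
$x^n-y_j^n$ is bounded for some $j\le J$, the mass of $B(x^n,3)$ tends to zero, uniformly
for $|t-t_n|\le1$. If $|x^n-y_j^n|\to\infty$ for all $j\le J$, its limit is at most
$s_{J+1}$.

We use \eqref{dilute} where $\chi_n=1$, and (i) near the points $y_j^n$. This gives
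\[
\limsup_{n\to\infty}\av{\Big\|\rho-\sum_{j\le J}\si_{m_j}(\cdot-y_j^n)\Big\|_\ga^\ga}_{t_n}\le\eta .
\]
The difference is bounded in $L^1$, so on average it is also small in $L^{6/5}$, and this
norm controls $W^{1/2}$. The interaction energy of two different stars tends to zero.
Let $\eta\to0$, and let $J$ exhaust the family. With $U_*:=\sum_jU(\si_{m_j})$ we obtain
from \eqref{star}
\begin{equation}\label{avlim}
\av U_{t_n}\to U_*,\qquad \av W_{t_n}\to3(\ga-1)U_* .
\end{equation}
By \eqref{kin}, $E_\infty=\lim\av E_{t_n}=(4-3\ga)U_*$. Thus $U_*=U_\infty$.

\medskip
(iii) The sequence $t_n$ in (ii) was arbitrary. So \eqref{avlim} and \eqref{slow} give
$W(t)\to3(\ga-1)U_\infty$, and (ii) with Fatou's lemma gives $\liminf U(t)\ge U_\infty$.
Outside a null set,
\[
\frac12\int\rho|u|^2dx+U(t)=E(t)+W(t)\to U_\infty .
\]
Both claims follow outside this null set. Since $\rho\in C([0,\infty);L^1)$, the function
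$U(t)$ is lower semicontinuous, so no exceptional set is needed for $U$. \qed

\subsection{Proof of Proposition \ref{p2}}

The key step is the following flux estimate. Given $t_0\ge1$ and $x_0\in\R^3$, write
$B_r=B(x_0,r)$, $I_r=(t_0-r,t_0+r)$, $Q_r=I_r\times B_r$, and
\[
F^r:=\N(\rho\mathbf 1_{B_r}),\qquad
Y(r):=\sup_{t\in I_r}\int_{B_r}\rho\,dx+\iint_{Q_r}P\,dxdt .
\]

\begin{lemma}\label{l:flux}
Let $0<a\le\frac15$ and $G\ge1$. There are $\ep_0>0$ and $C$, which depend also on $a$ and
$G$, with the following property. Suppose that $d:=d(t_0)\le\ep_0$, that
$Y(4a)\le\ep_0$, and that
\[
|\na(F-F^{4a})-v|\le|v|/8\quad\text{in }Q_{3a}
\]
for a constant vector $v$ with $1/G\le|v|\le G$. Then
\begin{equation}\label{flux}
\sup_{t\in I_a}\int_{B_a}\rho\,dx\le Cd,\qquad \iint_{Q_a}\rho|u|\,dxdt\le Cd^2 .
\end{equation}
\end{lemma}

\begin{proof}
For $a\le r<R\le3a$ put $\de=(R-r)/5$. Call the pair $(r,R)$ \emph{good} if
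\begin{equation}\label{good}
|\na(F-F^R)-v|\le|v|/4\quad\text{in }I_R\times B_{R-\de}.
\end{equation}
The mass in $B_{4a}\setminus B_R$ creates a field of size at most $\ep_0\de^{-2}$ in
$B_{R-\de}$. So for small $\ep_0\le1$, every pair with $R-r\ge a/16$ is good.

Let $\chi_s(x)$ and $\vp_s(t)$ be cut-off functions with values in $[0,1]$. They equal one
on $B_s$ and $I_s$ respectively, vanish outside $B_{s+\de}$ and $I_{s+\de}$, and satisfy
$|\na\chi_s|\le1/\de$ and $|\vp_s'|\le C\de^{-1}\vp_s^{1/2}$. All test fields below vanish
outside $B_{R-\de}$.

\smallskip
\emph{Step 1. For every good pair,}
\begin{equation}\label{dg}
Y(r)\le C\de^{-4}\big(d+Y(R)^{7/6}\big).
\end{equation}
Write $Y=Y(R)$. We may assume $Y>0$. Let $\ka=Y^{1/2}$ and
$g=\chi_{r+2\de}h(\rho/\ka)$. For $t\in I_R$ we have $\|g\|_1\le2Y^{1/2}$, hence
$|\Gamma_\de*g|\le CY^{1/6}$ and $k_\de*g\le C\de^{-3}Y^{1/2}$. By \eqref{good} and \eqref{hls},
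\[
\int_{B_{R-\de}}\rho|\na F|\,dx\le C\int_{B_R}\rho\,dx+C\|\rho\|_{L^{3/2}(B_R)}^2
\le C\int_{B_R}(\rho+P)\,dx .
\]
Where $\rho\le\ka$ we have $P\le\ka^{\ga-1}\rho\le Y^{1/4}\rho$. So \eqref{pid}, with
$\ell=\de$ and $\vp=\vp_{r+2\de}$, yields
\begin{equation}\label{dg1}
\iint_{Q_{r+2\de}}P\,dxdt\le C\de^{-3}(d+Y^{7/6}).
\end{equation}

Next use \eqref{test} with $w=\chi_{r+\de}v$ and $\vp=\vp_{r+\de}$. By \eqref{good},
$\na(F-F^R)\cdot v\ge\frac34|v|^2$. By \eqref{self} and \eqref{hls}, the contribution of
$F^R$ is at most
\[
C\de^{-1}\int_{I_R}\|\rho\|_{L^1(B_R)}\|\rho\|_{L^{3/2}(B_R)}\,dt\le C\de^{-1}Y^{5/3}.
\]
The pressure term is controlled by \eqref{dg1}. Hence
$\iint_{Q_{r+\de}}\rho\le C\de^{-4}(d+Y^{7/6})$. Finally, \eqref{slow} with $\psi=\chi_r$
turns this into a bound for $\sup_{I_r}\int_{B_r}\rho$. This proves \eqref{dg}.

\smallskip
\emph{Step 2. The linear bound.} We iterate \eqref{dg} in the manner of De Giorgi. Let
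$r_j=2a+2^{-j}a$, $Y_j=Y(r_j)$ and $\Lambda=2^{24}$. Suppose that
$Y_i\le\ep_0\Lambda^{-i}$ for all $i\le j$, which is true for $j=0$.

Then the pair $(r_{j+1},r_j)$ is good. Indeed, on the ball which appears in \eqref{good}
for this pair, the mass in $B_{4a}\setminus B_{r_0}$ creates a field of size at most
$C\ep_0$. For $i<j$, the mass in $B_{r_i}\setminus B_{r_{i+1}}$ lies at distance at least
$2^{-i}a/20$ from that ball, and creates a field of size at most $C4^iY_i$. The sum is at
most $C\ep_0\le|v|/8$.

If in addition $Y_j^{7/6}\ge d$, then \eqref{dg} gives
\[
Y_{j+1}\le C16^jY_j^{7/6}\le C\ep_0^{7/6}\Lambda^{-j}\le\ep_0\Lambda^{-j-1}
\]
for small $\ep_0$. So either $Y_j^{7/6}<d$ for some $j$, or $Y_j\to0$. In both cases
$Y(2a)^{7/6}\le d$. One more application of \eqref{dg} gives
\begin{equation}\label{lin}
Y(3a/2)\le Cd .
\end{equation}
This contains the first part of \eqref{flux}.

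\smallskip
From now on $a\le r<R\le3a/2$ and $R-r\ge a/16$, so powers of $\de$ are absorbed in $C$.
Split $\rho=\rho_-+\rho_+$ with $\rho_+=\rho\mathbf 1_{\{\rho>1\}}$, and note that
$\rho_-\le2b_0(\rho)$. Set
\[
Z_-(r):=\int_{I_r}W\big(b_0(\rho)\mathbf 1_{B_r}\big)\,dt,\qquad
Z_+(r):=\iint_{Q_r}\rho_+^\ga\,dxdt .
\]

\emph{Step 3. Low densities:}
\begin{equation}\label{low}
Z_-(r)\le Cd^2+Cd^{1/3}Z_+(R).
\end{equation}
Let $\hat v=v/|v|$, and consider the truncated Stokeslet
\[
S(x):=\operatorname{curl}\Big(\big(1-h(|x|/\de)\big)\frac{\hat v\times x}{|x|}\Big).
\]
It is divergence free, vanishes for $|x|\ge\de$, and satisfies $|S|\le C|x|^{-1}$ and
$|\na S|\le C|x|^{-2}$. For $|x|<\de/2$,
\[
S(x)=\frac{\hat v}{|x|}+\frac{(\hat v\cdot x)x}{|x|^3},\qquad\text{so}\qquad
\hat v\cdot S(x)\ge\frac1{|x|},\quad|S(x)|\le\frac2{|x|}.
\]
Consequently
\begin{equation}\label{pos}
\xi\cdot S(x)\ge\frac{|v|}{2|x|}-C\qquad\text{for all }x\ne0\text{ and }|\xi-v|\le|v|/4 .
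\end{equation}

Take $g=\chi_rb_0(\rho)$ and $w=S*g$. For $t\in I_R$ we have $\|g\|_1\le Cd$ by
\eqref{lin}. From \eqref{hls}, \eqref{dual}, \eqref{geq} and Young's convolution
inequality we get
\[
\div w=0,\qquad\|\na w\|_\infty\le Cd^{1/3},\qquad\|\na w\|_2\le CW(g)^{1/2},\qquad
\|w_t\|_6\le C\|\na u\|_2 .
\]
By \eqref{good} and \eqref{pos}, $\na(F-F^R)\cdot w\ge\frac{|v|}2\N g-Cd$ in $B_{R-\de}$.
Since $\rho\ge g$, it follows that
\[
\int\rho\na(F-F^R)\cdot w\,dx\ge|v|W(g)-Cd^2 .
\]
For the remaining part of the force, \eqref{self}, \eqref{hls} and \eqref{lin} give
\[
\Big|\int\rho\na F^R\cdot w\,dx\Big|
\le Cd^{1/3}\Big(\|\rho_-\|_{L^{6/5}(B_R)}^2+\|\rho_+\|_{L^{6/5}(B_R)}^2\Big)
\le Cd^{1/3}\Big(d^{5/3}+\int_{B_R}\rho_+^\ga dx\Big).
\]
Thus \eqref{test} with $\vp=\vp_r$ yields
\[
\int\vp_rW(g)\,dt\le Cd^2+Cd^{1/3}Z_+(R)+Cd\Big(\int\vp_rW(g)\,dt\Big)^{1/2},
\]
and \eqref{low} follows.

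\smallskip
\emph{Step 4. High densities:}
\begin{equation}\label{high}
Z_+(r)\le Cd^2+CZ_-(R)+Cd^{1/3}Z_+(R).
\end{equation}
Now take $g=\chi_rh(\rho)$ and $w=\Gamma_\de*g$. Again $\|g\|_1\le Cd$, so by \eqref{cz}
\[
k_\de*g\le Cd,\qquad\|w\|_\infty+\|\na w\|_3\le Cd^{1/3},\qquad
\|\na w\|_2^2\le C\|g\|_2^2\le C\int Pg\,dx .
\]
In particular $\iint\vp_rP\,(k_\de*g)\le Cd^2$ by \eqref{lin}. Let
$F_\pm=\N(\rho_\pm\mathbf 1_{B_R})$. By \eqref{hls}, $\|\na F_-\|_\infty\le C$ and
$\|\na F_+\|_3^2\le C\int_{B_R}\rho_+^\ga$. Using \eqref{good}, \eqref{self} and
\eqref{dual}, we find
\begin{align*}
\Big|\int\rho\na F\cdot w\,dx\Big|
&\le C\int_{B_R}(\rho_-+\rho_+)|w|\,dx+C\int\big(|\na F_-|^2+|\na F_+|^2\big)|\na w|\,dx\\
&\le CW\big(b_0(\rho)\mathbf 1_{B_R}\big)^{1/2}\|g\|_2+Cd^{1/3}\int_{B_R}\rho_+^\ga dx .
\end{align*}
So \eqref{pid} gives
\[
\iint\vp_rPg\le Cd^2+Cd^{1/3}Z_+(R)+C\big(d+Z_-(R)^{1/2}\big)\Big(\iint\vp_rPg\Big)^{1/2},
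\]
which proves \eqref{high}.

\smallskip
\emph{Step 5. Conclusion.} Combine \eqref{low} and \eqref{high} through an intermediate
radius. This gives $Z_+(r)\le Cd^2+Cd^{1/3}Z_+(r+a/8)$ for $a\le r\le11a/8$. Starting
from $Z_+(3a/2)\le Cd$, three applications give $Z_+(9a/8)\le Cd^2$. Then
$Z_-(a)\le Cd^2$ by \eqref{low}. By \eqref{dual} and \eqref{kin},
\[
\iint_{Q_a}\rho|u|\le CZ_-(a)^{1/2}d+Z_+(a)^{1/2}\Big(\iint_{Q_a}\rho|u|^2\Big)^{1/2}\le Cd^2 .
\qedhere
\]
\end{proof}

We now prove Proposition \ref{p2}. Constants may depend on $m$. Let
$R_*:=\max\{R(m'):m/2\le m'\le M\}$. Fix $\psi\in C_c^\infty(B(0,5R_*);[0,1])$ with
$\psi=1$ on $B(0,4R_*)$, and let $\Sigma:=\{4R_*\le|x|\le5R_*\}$. Define
\[
\cM(t,z):=\int\rho(t,z+x)\psi(x)\,dx,\qquad \mathcal V(t,z):=\int\rho(t,z+x)\,x\,\psi(x)\,dx .
\]
Call $(t,z)$ \emph{centered} if $\cM(t,z)\ge m/2$ and $|\mathcal V(t,z)|\le mR_*/2$.

\smallskip
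\emph{Step 1. Centered points at late times.} Let $(s_k,z_k)$ be centered, with
$s_k\to\infty$. Let $\si=\si_{m'}(\cdot-y)$ be a limit given by Proposition \ref{p1}(i).
Then $m'\ge\int\si\psi\ge m/2$, so $R(m')\le R_*$. From
\[
y\int\si\psi\,dx=\int\si\,x\,\psi\,dx-\int\si\,(x-y)\,\psi\,dx
\]
we get $|y|\le2R_*$. Thus $\si$ vanishes outside $B(0,3R_*)$, and along the subsequence
\begin{equation}\label{cent}
\cM(s_k,z_k)\to m',\qquad\mathcal V(s_k,z_k)\to m'y .
\end{equation}

Outside $B(0,3R_*)$ the field of $\si$ is $-m'(x-y)/|x-y|^3$. Let $x_0\in\Sigma$, and let
$v$ be the value of this field at $x_0$. Then $1/G\le|v|\le G$ for some
$G=G(m,M,\ga)$. With $a:=\min\{1/5,R_*/200\}$, the field differs from $v$ by at most
$|v|/16$ on $B(x_0,3a)$, and $\si=0$ on $B(x_0,4a)$.

Consider Lemma \ref{l:flux} at the points $(s_k,z_k+x_0)$. By Proposition \ref{p1}(i),
$Y(4a)\to0$, and after translation $\na(F-F^{4a})$ converges to the field of $\si$
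uniformly in $Q_{3a}$. Both convergences are uniform in $x_0\in\Sigma$. Arguing by
contradiction, we conclude that there is $T\ge1$ with the following property. If
$(t_0,z)$ is centered and $t_0\ge T$, then \eqref{flux} holds at $(t_0,x_0)$ for every
$x_0\in z+\Sigma$, and
\begin{equation}\label{shell}
\int\rho(t_0,z+x)\,|x|\,|\na\psi(x)|\,dx\le m/4 .
\end{equation}

\emph{Step 2. The curve.} The function $\mathcal V$ is bounded, continuous, and uniformly
Lipschitz in $z$. Let $X=X_n$ solve
\[
X'=\mathcal V(t,X),\qquad X(t_n)=y_n,
\]
and write $V(t)=X'(t)$ and $\cM(t)=\cM(t,X(t))$. By hypothesis $\cM(t_n)\to m$ and
$V(t_n)\to0$. Hence
\[
\ep_n:=|V(t_n)|^2+\int_{t_n-1}^\infty\|\na u\|_2^2\,dt\to0 .
\]
Let $n$ be large, and let $[t_n,T_n)$ be the maximal interval on which $(t,X(t))$ is
centered. By the continuity equation, with $\rho,u$ evaluated at $(t,X(t)+x)$,
\begin{equation}\label{ode}
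\cM'=\int\rho\,(u-V)\cdot\na\psi\,dx,\qquad
V'=\int\rho\,(\psi\mathbb I+x\otimes\na\psi)(u-V)\,dx .
\end{equation}
On $[t_n,T_n)$, the bound $\cM\ge m/2$ together with \eqref{kin} and \eqref{shell} gives
\begin{equation}\label{vdec}
\frac12\frac d{dt}|V|^2\le C\|\na u\|_2|V|-\frac m4|V|^2\le C\|\na u\|_2^2-\frac m8|V|^2 .
\end{equation}
Therefore
\begin{equation}\label{vb}
\sup_{[t_n,T_n)}|V|^2+\int_{t_n}^{T_n}|V|^2dt\le C\ep_n .
\end{equation}

\emph{Step 3. The mass.} Since $|V|\le5R_*M$, there is $\tau_0\in(0,a]$, independent of
$n$, such that $X$ moves by at most $a/2$ in time $\tau_0$. The $a/2$-neighborhood of
$\Sigma$ is covered by a fixed number of balls of radius $a$ centered in $\Sigma$. So for
$t_0\in[t_n,T_n)$, Step 1 gives
\[
\sup_{t_0\le t<t_0+\tau_0}\int_{X(t)+\Sigma}\rho\,dx\le Cd(t_0),\qquad
\int_{t_0}^{t_0+\tau_0}\!\!\int_{X(t)+\Sigma}\rho|u|\,dxdt\le Cd(t_0)^2 .
\]
We sum over the times $t_0=t_n+k\tau_0<T_n$, for which $\sum d(t_0)^2\le C\ep_n$. By
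\eqref{ode}, \eqref{vb} and the Cauchy--Schwarz inequality,
\begin{equation}\label{mb}
\int_{t_n}^{T_n}|\cM'|\,dt\le C\ep_n .
\end{equation}

For large $n$, \eqref{vb} and \eqref{mb} keep $\cM\ge3m/4$ and $|V|\le mR_*/4$. Hence
$T_n=\infty$. As $t\to\infty$, $V(t)\to0$ by \eqref{vdec}, and $\cM(t)$ tends to a limit
$m^{(n)}$ by \eqref{mb}. Also $m^{(n)}\to m$ as $n\to\infty$. By Proposition \ref{p1}(i) and
\eqref{cent}, $\rho(t,X(t)+\cdot)\to\si_{m^{(n)}}$ in $L^1_\loc$. So $X_n$ is a track of
mass $m^{(n)}$.

Finally, let $s_n\ge t_n$. By \eqref{vb} and \eqref{mb}, $\cM(s_n,X_n(s_n))\to m$ and
$\mathcal V(s_n,X_n(s_n))\to0$. Thus \eqref{cent} gives \eqref{unif}. \qed

\subsection{Proof of Proposition \ref{p3}}

Suppose that $U_\infty=0$. Then $U(t)\to0$ and $E_\infty=0$. By \eqref{en} and \eqref{kin},
\begin{equation}\label{posE}
E(t)\ge\mu\int_t^\infty\|\na u\|_2^2\,ds\ge0\ \text{ for a.e. }t,\qquad
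\av W_\tau\le\av U_\tau+Cd(\tau)^2 .
\end{equation}
A static state has $W=3(\ga-1)U>U$. So \eqref{posE} should force the gas to dissipate
energy, and the next lemma makes this quantitative.

\begin{lemma}\label{l:vir}
If $U_\infty=0$, then $d(\tau)^2/\av U_\tau^5\to\infty$ as $\tau\to\infty$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence $\tau\to\infty$ along which $A:=\av U_\tau>0$ and
$d:=d(\tau)$ satisfy
\begin{equation}\label{contra}
A\to0,\qquad d=O(A^{5/2}),\qquad \av W_\tau\le A+o(A).
\end{equation}
Fix $\ep\in(0,1)$. The symbol $o(\cdot)$ refers to this sequence with $\ep$ fixed, and $C$
does not depend on $\ep$. Let $\Pi$ be the measure $\av P_\tau dx$, whose total mass is
$(\ga-1)A$.

\smallskip
\emph{Step 1. The pressure sits on small balls.} Define $\ka,m,\ell$ by
\[
\ka^{\ga-1}=\ep A,\qquad m=\ep^{3/2}\ka^{(3\ga-4)/2},\qquad \ell=\ep^{-3/2}\ka^{(\ga-2)/2}.
\]
Then $\vartheta=\ep$ in Lemma \ref{l:dilute}, and $\ka,m\to0$. Since $\ga>3/2$, for
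$\ka\le1$ we also have
\begin{equation}\label{scales}
\frac m\ell=\ep^4A,\qquad m\ell=\ka^{2\ga-3}\ge(\ep A)^2,\qquad \ka\ge(\ep A)^2,\qquad
\ell^{-1}\ka^{-1/3}\le(\ep A)^{-1/2}.
\end{equation}

Choose $s\in(\tau-1,\tau+1)$ with $W(s)\le2A$, and let
$H:=\{x:\int_{B(x,4\ell)}\rho(s)\ge m/2\}$. Let $z_1,\dots,z_N$ be a maximal
$8\ell$-separated subset of $H$, possibly empty. The balls $B(z_i,4\ell)$ are disjoint, so
\begin{equation}\label{points}
N\le\frac{2M}m,\qquad\sum_{i,j=1}^N\frac{m^2}{|z_i-z_j|+8\ell}\le8W(s)\le16A .
\end{equation}
By \eqref{contra} and \eqref{scales}, $d=o(m\ell)$. Hence \eqref{slow} shows that
$\int_{B(x,3\ell)}\rho(t)\le m$ for $x\notin H$ and $|t-\tau|\le1$. Apply Lemma
\ref{l:dilute} with $\chi=\min\{1,(\ell^{-1}\dist(x,\{z_i\})-9)_+\}$, whose support does not
meet $H$. By \eqref{contra} and \eqref{scales}, the last two terms of \eqref{dilute} are
$o(A)$. With $D_i:=\ol{B(z_i,10\ell)}$ we obtain
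\begin{equation}\label{bad1}
\Pi\Big(\R^3\setminus\bigcup_iD_i\Big)\le C\ep A+o(A).
\end{equation}

\emph{Step 2. An intermediate scale.} Let $n(L)$ be the number of pairs $(i,j)$, including
$i=j$, with $|z_i-z_j|\le2L$. By \eqref{points},
\[
\sum_{k\ge0}\frac{n(2^k\ell)}{2^k\ell}\le\frac{CA}{m^2}.
\]
The number of $k$ with $m^{-1/4}\le2^k\le m^{-1/2}$ tends to infinity. So we can choose $L$
with
\begin{equation}\label{L}
m^{-1/4}\ell\le L\le m^{-1/2}\ell,\qquad n(L)=o(LA/m^2).
\end{equation}
Partition $\R^3$ into a grid of half-open cubes of side $L$. Let $\mathcal E$ be the set of
points within distance $2\ep L$ of their faces. Averaging over translations of the grid, we
may assume that
\begin{equation}\label{bad2}
\Pi(\mathcal E)\le C\ep A .
\end{equation}
Call a cube \emph{crowded} if it contains more than $\ep L/(60\ell)$ of the points $z_i$.
The number $N_c$ of crowded cubes satisfies $N_c(\ep L/(60\ell))^2\le n(L)$. By
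\eqref{scales}, \eqref{points} and \eqref{L},
\begin{equation}\label{small}
N_cL=o(A\ell^2/m^2)=o(A^{-1}),\qquad NL^3\le2Mm^{1/2}(\ell/m)^3=o(A^{-3}).
\end{equation}

\emph{Step 3. The test field.} We first treat the crowded cubes. Let $\cF_0$ consist of the
closed balls of radius $2L$ concentric with them. In the notation of Lemma \ref{l:balls},
obtain $\cF_{k+1}$ from $\cF_k^*$ by doubling the radii. The sets $O_k:=\bigcup\cF_k$
increase with $k$. So there is $k\le1/\ep$ with
\begin{equation}\label{bad3}
\Pi(O_{k+1}\setminus O_k)\le C\ep A .
\end{equation}
Put $O^*:=\bigcup\cF_k^*$. We have $r(\cF_k^*)\le(2e)^{1+1/\ep}N_cL$, so $|O^*|=o(A^{-3})$ by
\eqref{small}. The balls of $\cF_k^*$ have radius at least $2L$. Hence every cube that meets
$O^*$ lies in $O_{k+1}$.

A cube $Q$ that does not meet $O^*$ is not crowded. For such $Q$, let $\cF_Q$ consist of the
balls $D_i$ with $z_i\in Q$ and $\dist(z_i,\partial Q)\ge\ep L$. Then
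$r(\cF_Q)\le\ep L/6$. Each ball of $\cF_Q^*$ contains one of these points $z_i$ and has
diameter at most $e\ep L/3<\ep L$. So it lies in the interior of $Q$. The terms of the sum
\[
w:=w_{\cF_k}+\sum_{Q\cap O^*=\emptyset}w_{\cF_Q}
\]
therefore have disjoint supports, and at most $N$ cubes contribute. Thus $w$ is
$1$-Lipschitz, and
\begin{equation}\label{wsmall}
\|\na w\|_2^2\le C(|O^*|+NL^3)=o(A^{-3}).
\end{equation}

We claim that $\na w=\mathbb I$ at almost every point $x\in D_i$ outside
$\mathcal E\cup(O_{k+1}\setminus O_k)$. Let $Q$ be the cube containing $x$. If $Q$ meets
$O^*$, then $x\in O_{k+1}$, and hence $x\in O_k$. If not, then $D_i\in\cF_Q$, because
$x\notin\mathcal E$ and $10\ell\le\ep L$ eventually. In both cases Lemma \ref{l:balls}(ii)
gives the claim. Elsewhere $\div w\ge-3$. By \eqref{bad1}, \eqref{bad2} and \eqref{bad3},
\begin{equation}\label{virlow}
\int\div w\,d\Pi\ge3(\ga-1)A-C\ep A-o(A).
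\end{equation}

\emph{Step 4. The virial inequality.} Use \eqref{test} with $q=\infty$, the first
inequality of \eqref{self}, and \eqref{contra}, \eqref{wsmall}. We get
\[
\int\div w\,d\Pi\le\av W_\tau+Cd\|\na w\|_2+Cd^2\le A+o(A).
\]
With \eqref{virlow} this gives $3\ga-4\le C\ep$, which is false for small $\ep$.
\end{proof}

We can now finish the proof of Proposition \ref{p3}. Let
$e_n:=\int_{2n}^\infty\|\na u\|_2^2dt$ and $d_n:=d(2n+1)$, so that $d_n^2=e_n-e_{n+1}$. By
Lemma \ref{l:vir}, $d_n>0$ for large $n$, and $\av U_{2n+1}=o(d_n^{2/5})$. Therefore
\eqref{posE}, \eqref{kin} and \eqref{slow} give
\begin{equation}\label{loj}
\mu e_{n+1}\le\av E_{2n+1}=o(d_n^{2/5}),\qquad
\sup_{[2n,2n+2]}W\le2\av W_{2n+1}+Cd_n^{2/3}=o(d_n^{2/5}).
\end{equation}
The first bound says that $(e_n-e_{n+1})/e_{n+1}^5\to\infty$. Now
\[
e_{n+1}^{-4}-e_n^{-4}\ge
\begin{cases}
15e_n^{-4}&\text{if }e_{n+1}\le e_n/2,\\
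(e_n-e_{n+1})/(8e_{n+1}^5)&\text{otherwise}.
\end{cases}
\]
So $e_{n+1}^{-4}-e_n^{-4}\to\infty$, and hence $e_n=o(n^{-1/4})$. For every large $K$ there
is thus $n\in[K,2K)$ with $d_n^2\le e_K/K\le K^{-5/4}$. By \eqref{loj},
\begin{equation}\label{Wsmall}
\liminf_{t\to\infty}t^{1/4}W(t)=0 .
\end{equation}

On the other hand, the gas cannot spread that fast. By \eqref{dual} and \eqref{loj},
$\int_{2n}^{2n+2}\|\rho u\|_1dt\le Cd_n^{6/5}$ for large $n$. By H\"older's inequality,
\[
\sum_{K\le n<2K}d_n^{6/5}\le K^{2/5}e_K^{3/5}=o(K^{1/4}).
\]
Summing over dyadic $K$, we get $\int_0^t\|\rho u\|_1ds=o(t^{1/4})$. Fix $\de>0$ and let
$R=\de t^{1/4}$. The continuity equation gives, for large $t$,
\[
\int_{B(0,2R)}\rho(t)\,dx\ge\int_{B(0,R)}\rho_0\,dx-\frac1R\int_0^t\|\rho u\|_1\,ds\ge\frac M2 .
\]
Hence $W(t)\ge M^2/(32\de t^{1/4})$ for all large $t$. This contradicts \eqref{Wsmall}. \qed

\section{Further discussion on the number of stars}\label{s:disc}

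Since $\beta>1$, the energy identity \eqref{enlim} carries information on the largest star.

\begin{corollary}\label{c1}
Let $(\rho,u)$, $M_j$ and $x_j$ be as in Theorem \ref{t1}.

{\rm(i)} If $E_0\le-\theta c_\ga M^\beta$ with $0<\theta\le1$, then
$M_1\ge\theta^{(3\ga-4)/(2\ga-2)}M$.

{\rm(ii)} We have $M_1=M$ if and only if there are $t_n\to\infty$ and $y_n\in\R^3$ with
\[
\lim_{R\to\infty}\sup_n\int_{|x-y_n|>R}\rho(t_n,x)\,dx=0 .
\]
In that case $\rho(t,x_1(t)+\cdot)\to\si_M$ in $L^1\cap L^\ga(\R^3)$ as $t\to\infty$.
\end{corollary}

\begin{proof}
(i) By \eqref{enlim} and $E\le E_0$, we have
$\theta M^\beta\le\sum_jM_j^\beta\le M_1^{\beta-1}M$.

(ii) If such a sequence exists, the limit in Proposition \ref{p1}(i) has mass $M$. By
Fatou's lemma and \eqref{ident}, $\sum_jM_j^\beta\ge M^\beta$, which forces $M_1=M$.
Conversely, let $M_1=M$. Then there is only one star, and \eqref{res} gives convergence in
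$L^\ga$. The limit has the full mass, so the convergence also holds in $L^1$. Thus we may
take $t_n=n$ and $y_n=x_1(n)$.
\end{proof}

In particular, if the initial energy is close to the energy $-c_\ga M^\beta$ of $\si_M$,
then a single star collects almost all of the mass.

We do not know whether $M_1<M$ can occur. Two distant stars attract each other, which
suggests that they should merge. However, the center of mass gives no control here. By
\eqref{enlim} the total momentum tends to zero, so it is not conserved in general, and
momentum is lost to infinity through the viscous stress. A star might then be drawn along a
long trail of light clouds, absorbing them one after another, and so escape from the other
stars. This scenario is only heuristic. It would be interesting to construct it, or to rule
it out for compactly supported data.

\begin{thebibliography}{99}

\bibitem{CHVY} {\sc J.A. Carrillo, S. Hittmeir, B. Volzone, Y. Yao}, {\em Nonlinear
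aggregation-diffusion equations: radial symmetry and long time asymptotics}, Invent. Math.
{\bf 218} (2019), 889--977.

\bibitem{Ch} {\sc S. Chandrasekhar}, {\em An Introduction to the Study of Stellar
Structure}, University of Chicago Press, Chicago, 1939.

\bibitem{CLW} {\sc M. Cheng, Z. Lin, Y. Wang}, {\em Turning point principle for stability
of viscous gaseous stars}, arXiv:2301.07328.

\bibitem{DFPS} {\sc B. Ducomet, E. Feireisl, H. Petzeltov\'a, I. Stra\v skraba}, {\em Global
in time weak solutions for compressible barotropic self-gravitating fluids}, Discrete
Contin. Dyn. Syst. {\bf 11} (2004), 113--130.

\bibitem{DZ} {\sc B. Ducomet, A. Zlotnik}, {\em Stabilization and stability for the
spherically symmetric Navier--Stokes--Poisson system}, Appl. Math. Lett. {\bf 18} (2005),
1190--1198.

\bibitem{F} {\sc E. Feireisl}, {\em Dynamics of Viscous Compressible Fluids}, Oxford
University Press, Oxford, 2004.

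\bibitem{FNP} {\sc E. Feireisl, A. Novotn\'y, H. Petzeltov\'a}, {\em On the existence of
globally defined weak solutions to the Navier--Stokes equations}, J. Math. Fluid Mech.
{\bf 3} (2001), 358--392.

\bibitem{FP} {\sc E. Feireisl, H. Petzeltov\'a}, {\em Large-time behaviour of solutions to
the Navier--Stokes equations of compressible flow}, Arch. Ration. Mech. Anal. {\bf 150}
(1999), 77--96.

\bibitem{JT} {\sc J. Jang, I. Tice}, {\em Instability theory of the Navier--Stokes--Poisson
equations}, Anal. PDE {\bf 6} (2013), 1121--1181.

\bibitem{J} {\sc R.L. Jerrard}, {\em Lower bounds for generalized Ginzburg--Landau
functionals}, SIAM J. Math. Anal. {\bf 30} (1999), 721--746.

\bibitem{KPX} {\sc L. Kang, Y. Peng, C. Xiong}, {\em Nonlinearly exponential stability for
Lions--Feireisl's weak solutions to the barotropic compressible Navier--Stokes equations
with large potential external forces}, arXiv preprint, June 2025.

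\bibitem{L1} {\sc P.L. Lions}, {\em The concentration-compactness principle in the calculus
of variations. The locally compact case, part 1}, Ann. Inst. H. Poincar\'e Anal. Non
Lin\'eaire {\bf 1} (1984), 109--145.

\bibitem{L2} {\sc P.L. Lions}, {\em Mathematical Topics in Fluid Mechanics. Vol. 2:
Compressible Models}, Oxford University Press, New York, 1998.

\bibitem{LXZ} {\sc T. Luo, Z. Xin, H. Zeng}, {\em On nonlinear asymptotic stability of the
Lane--Emden solutions for the viscous gaseous star problem}, Adv. Math. {\bf 291} (2016),
90--182.

\bibitem{Mu} {\sc J. Muhammad}, {\em On global existence of weak solutions for compressible
self-gravitating fluids with unbounded domains}, Theor. Appl. Mech. (2025),
doi:10.2298/TAM250226019M.

\bibitem{NS} {\sc A. Novotn\'y, I. Stra\v skraba}, {\em Stabilization of weak solutions to
compressible Navier--Stokes equations}, J. Math. Kyoto Univ. {\bf 40} (2000), 217--245.

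\bibitem{PSW} {\sc Y.F. Peng, X.D. Shi, Y.S. Wu}, {\em Exponential decay for
Lions--Feireisl's weak solutions to the barotropic compressible Navier--Stokes equations in
3D bounded domains}, Indiana Univ. Math. J. {\bf 70} (2021), 1813--1831.

\bibitem{R} {\sc G. Rein}, {\em Non-linear stability of gaseous stars}, Arch. Ration. Mech.
Anal. {\bf 168} (2003), 115--130.

\bibitem{S} {\sc E. Sandier}, {\em Lower bounds for the energy of unit vector fields and
applications}, J. Funct. Anal. {\bf 152} (1998), 379--403.

\bibitem{SX} {\sc X. Song, C. Xiong}, {\em Uniform exponential stability for finite energy
weak solutions to the barotropic compressible Navier--Stokes equations with large potential
external forces}, arXiv:2610.35320.

\bibitem{WZZ} {\sc D. Wang, J. Zhang, S. Zhu}, {\em Global dynamics of viscous gaseous stars
in a physical vacuum}, arXiv:2607.09189.

\end{thebibliography}
\end{document}
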